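\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\spt}{\operatorname{spt}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Remark}[theorem]{Remark}

\begin{document}

\title[Pure discrete spectrum for reducible Pisot substitutions]{An algebraic characterization of pure discrete spectrum for reducible Pisot substitutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the tiling flow of a primitive substitution with irrational Pisot inflation has pure discrete spectrum if and only if every null-homologous cycle with nonzero conjugate areas generates the eventual range of the twisted homology under the Fourier matrix. Neither irreducibility nor unimodularity is assumed. When the condition fails, some nonzero integer combination of translates of the sets of tile positions has no Bragg peaks. We deduce a test for pure discrete spectrum at roots of unity. For integer and quadratic unit inflations we also show that the coincidence rank divides a number read off from the characteristic polynomial.
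\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Which substitution tilings of the line are pure point diffractive? In dynamical terms, for which primitive substitutions $\phi$ does the tiling flow $(\Omega_\phi,\R)$ have pure discrete spectrum? The inflation $\lambda$ must be a Pisot number (\cite{S1}), in which case we call $\phi$ a \emph{Pisot substitution}. The Pisot substitution conjecture (see \cite{ABBLS}) asserts that nothing more is needed when the characteristic polynomial of the substitution matrix is irreducible. This was proved for two letters in \cite{BD,HS}. Several proofs of the general case have recently been announced; see \cite[Remark 1.1]{BMNST} and also \cite{N}.

Irreducibility is not preserved by conjugacy, and it often fails for the substitutions that arise from numeration or from recoding. Among reducible Pisot substitutions both kinds of spectrum occur, even for one and the same matrix. Any single example can be settled by an overlap algorithm (\cite{S1,AL}), and there are sufficient conditions. Barge obtained pure discrete spectrum when $\phi$ is injective on initial letters and constant on final letters (\cite{B2}), and then for all $\beta$-substitutions (\cite{B3}). In the other direction, the Thue--Morse substitution has continuous spectrum for a visible algebraic reason: its Fourier matrix is block triangular. The purpose of this article is to show that, for irrational $\lambda$, a reason of this kind is the only one possible, and to say exactly which triangular forms count.

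Let $G$ be the group generated by the return vectors of $\phi$. The tiles in the $G$-orbit of a tiling are the edges of a $G$-cover of the Anderson--Putnam graph. The cycles of this cover span a finite-dimensional vector space over the fraction field of $\Z[G]$, the \emph{twisted homology}. The substitution $\Phi$ acts on this space semilinearly by the Fourier matrix, and we let $H$ denote its eventual range. A cycle is \emph{essential} if it projects to zero in the homology of the graph and encloses nonzero signed area in each of the planes formed by the physical coordinate and one of its Galois conjugates. Precise definitions are in Section \ref{background}.

\medskip
\noindent\textbf{Theorem} (Theorem \ref{main} below). \emph{Let $\phi$ be a primitive Pisot substitution with irrational inflation. Then $(\Omega_\phi,\R)$ has pure discrete spectrum if and only if, for every essential cycle $z$, the span of $z,\Phi z,\Phi^2z,\ldots$ contains $H$. If it does not have pure discrete spectrum, then some nonzero finite integer combination of translates of the Dirac combs of tile positions has no Bragg peaks.}
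\medskip

The condition does not mention coincidences or the order of the real line. The proof has three steps.
\begin{enumerate}
\item Call a cycle \emph{null} if, over a dense set of points, its tiles cancel after enough substitutions. The null cycles span a $\Phi$-invariant subspace, and this subspace does not contain $H$ when the spectrum is not pure discrete.
\item There is always an essential null cycle. It is cut out of the difference between a maximal non-coincident family of tilings and a translate of that family.
\item Conversely, a linear form that kills the orbit of an essential cycle, but not $H$, defines a nonzero weighted Dirac comb. A first-order expansion at the trivial character shows that each Bragg amplitude of this comb, multiplied by a nonzero area, is zero.
\end{enumerate}

The orbit of an essential cycle spans at least $d-1$ dimensions, where $d$ is the degree of $\lambda$. For irreducible $\phi$ this is all there are, so the theorem contains the irreducible case. We claim no priority for that case. We have not examined the announced proofs, and steps (1) and (2) may have ideas in common with them. Our concern is the reducible case and the equivalence.

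Section \ref{applications} gives two applications. The first is that irreducibility may be tested at any nontrivial periodic character of $G$ in place of the trivial one (Corollary \ref{test}). The second uses only the substitution matrix. If $\lambda$ is an integer or a quadratic unit, and the characteristic polynomial is $p(x)q(x)$ with $p$ the minimal polynomial of $\lambda$, then the coincidence rank divides $q(\lambda)$ (Theorem \ref{congruence}). Barge proved in \cite{B1} that coincidence rank two and odd norm force $\dim H^1(\Omega_\phi)\ge 2d-1$, and asked for an extension to higher coincidence rank. For quadratic units we obtain $\dim H^1(\Omega_\phi)\geq4$ for every coincidence rank greater than one. We have not been able to prove either of these last two results in higher degree.

Several ingredients come from earlier work. The theory of the coincidence rank is from \cite{BKw,BBK,BK}. Comparing configurations in a maximal non-coincident family is the idea of \cite{BD}, and Lemma \ref{classes} adapts an argument in \cite{B2}. The Fourier matrix, or spectral cocycle, is a standard tool for studying continuous spectrum (\cite{BGM,BuS}). For substitutions of constant length, Theorem \ref{congruence} is essentially Friedman's theorem on road colorings (\cite{F}; compare \cite{BBJS}). Our proof in degree two combines his counting argument with a discrete form of the dual tiling used in \cite{BKw}.

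\section{Background and Notation}\label{background}

Throughout, $\phi$ is a primitive, non-periodic Pisot substitution on $\{1,\ldots,n\}$, with matrix $A$ and inflation $\lambda$ of degree $d$. Non-periodicity is automatic when $d\ge2$. Let $\theta_1=\mathrm{id},\theta_2,\ldots,\theta_d$ be the embeddings of $K=\Q(\lambda)$ in $\C$, and put $\lambda_j=\theta_j(\lambda)$. The tile lengths form a left Perron eigenvector $\omega\in K^n$. The frequencies of the tiles per unit length form the right Perron eigenvector $u$ with $\omega u=1$. A tile $\tau$ has length $|\tau|$ and left endpoint $x_\tau$. Inflation and subdivision of tiles, patches and tilings is denoted by $\Phi$. It is a homeomorphism of $\Omega=\Omega_\phi$, and the translation flow on $\Omega$ is minimal and uniquely ergodic (see \cite{AP}). We write $\e(t)=\exp(2\pi i t)$.

A \emph{return vector} is a number $v$ such that $\tau$ and $\tau+v$ belong to one tiling of $\Omega$. The return vectors generate a group $G\subset\sum\Z\omega_i$. Since $\lambda G\subset G$, this group is free of rank $d$.

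Let $\pi_{max}$ be the map onto the maximal equicontinuous factor. We use the following two results.

\begin{itemize}
\item[(A)] (\cite{S1,S2}) Eigenfunctions of the flow can be chosen continuous, so two tilings have the same image under $\pi_{max}$ exactly when all eigenfunctions agree on them. A real number $\beta$ is an eigenvalue if and only if $\e(\beta\lambda^kg)\to1$ for all $g\in G$.
\item[(B)] (\cite{BK}; see also \cite[Theorem 4]{B1}) The fibers of $\pi_{max}$ are finite and are permuted by $\Phi$. There is an integer $r$, the \emph{coincidence rank}, such that each fiber contains $r$ tilings whose images under every $\Phi^k$ are pairwise disjoint, while no fiber contains $r+1$ pairwise disjoint tilings. The spectrum is pure discrete if and only if $r=1$. If $T,T'$ lie in one fiber, then there are two tilings in $\Omega$ that share a tile and contain, respectively, the tiles of $T$ and of $T'$ at the origin.
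\end{itemize}

Choose $T\in\Omega$ with endpoints in $K$ and set $\TT=\{\tau+g:\tau\in T,\ g\in G\}$. By minimality, a tiling of $\Omega$ with one tile in $\TT$ is contained in $\TT$. Hence $\Phi(\TT)\subset\TT+a$ for some $a\in K$. After translating $T$ by $a/(1-\lambda)$ we may assume that $\Phi(\TT)\subset\TT$. The endpoints of tiles in $\TT$ lie in a finitely generated subgroup of $K$, and a subset of this subgroup on which all the $\theta_j$ are bounded is finite.

The left endpoint of a tile in $\Phi(\tau)$ is $\lambda x_\tau+p$, with $p$ in a finite set, and $|\lambda_j|<1$ for $j\ge2$. So the patch of $\Phi^k(T)$ at the origin takes finitely many values as $k$ varies, and $\TT$ contains a $\Phi$-periodic tiling. In the fiber of this tiling fix $S_1,\ldots,S_r$ as in (B), and let $S=S_1\cup\cdots\cup S_r$. The $S_i$ are $\Phi$-periodic, and they are contained in $\TT$ by the last statement of (B). Tracing a tile of $S_i$ back through its ancestors to a bounded neighborhood of the origin gives
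\begin{equation}\label{bounded}
\sup_{\tau\in S}|\theta_j(x_\tau)|<\infty\qquad(2\le j\le d).
\end{equation}

Let $\tilde\Gamma$ be the graph whose edges are the tiles in $\TT$, the right end of $\tau$ being glued to the left end of $\tau'$ whenever these tiles are consecutive in some tiling of $\Omega$. The group $G$ acts freely on $\tilde\Gamma$, and the quotient $\Gamma$ is the Anderson--Putnam graph, with $n$ edges. Let $b\le n$ be the first Betti number of $\Gamma$. The graph $\tilde\Gamma$ is connected, because each $T+g$ is a path in it, and $T+g$ meets $T+g+v$ for every return vector $v$.

Let $\Lambda=\Z[G]$, with monomials $X^g$, and let $\F$ be its fraction field. Choose one tile $\rho_i\in\TT$ of each type and write $X^g\rho_i$ for $\rho_i+g$. The \emph{chains} $z=\sum m_\tau\tau$, which are finite integer combinations of tiles in $\TT$, then form the module $\Lambda^n\subset\F^n$. The support $\spt z$ is the union of the tiles with $m_\tau\neq0$. Substitution acts by
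$$\Phi z=B\,\sigma(z),\qquad \sigma(X^g)=X^{\lambda g},$$
where the \emph{Fourier matrix} $B$ has columns $\Phi\rho_1,\ldots,\Phi\rho_n$. For a character $\chi$ of $G$, we write $z(\chi)$ and $B(\chi)$ for the result of replacing $X^g$ by $\chi(g)$. For the trivial character, $B(1)=A$.

Let $Z$ be the module of cycles of $\tilde\Gamma$. Its span $\F Z$ is the \emph{twisted homology}. It has dimension $b-1$, because the cokernel $\Z$ of the boundary map is a torsion $\Lambda$-module. Since $\Phi Z\subset Z$, the spans of the sets $\Phi^kZ$ decrease, and for $k\ge n$ they all equal one subspace $H$.

If $z=\sum m_\tau\tau$ is a cycle with $z(1)=0$, its \emph{areas} are
$$a_j(z)=\sum m_\tau|\tau|\,\theta_j(x_\tau)\qquad(2\le j\le d).$$
We call $z$ \emph{essential} if $z(1)=0$ and all its areas are nonzero. We write $W(z)$ for the $\F$-span of $z,\Phi z,\Phi^2z,\ldots$.

\section{Proof of the Main Theorem}

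Two tiles containing $t\notin K$ are \emph{eventually coincident at $t$} if, for some $k$, their images under $\Phi^k$ share the tile that contains $\lambda^kt$. This is an equivalence relation on the tiles of $\TT$ containing $t$, and we refer to its classes as the \emph{classes at $t$}.

\begin{lemma}\label{classes}
For a residual set of $t$ there are exactly $r$ classes at $t$, and for every $g\in G$ each of them contains exactly one tile of $S+g$.
\end{lemma}

\begin{proof}
The $r$ tiles of $S+g$ containing $t$ always lie in different classes. Eventual coincidence is an open condition and $\TT$ is countable. So it is enough to show that each $\tau\in\TT$ is eventually coincident with a tile of $S$ at a dense set of points of $\tau$.

Suppose this fails on an open interval $J\subset\tau$. Fix $t\in J$, and $g\in G$ with $\tau\in S_1+g$. Let $k\to\infty$ through multiples of the periods of the $S_i$, along a subsequence on which the $r+1$ tilings
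$$S_1-\lambda^kt,\ \ldots,\ S_r-\lambda^kt,\quad S_1+\lambda^kg-\lambda^kt$$
converge. By (A) their limits lie in one fiber. For large $k$, no two of these tilings share a tile in a given bounded interval. By \eqref{bounded}, the differences of bounded size between their endpoints lie in a finite set independent of $k$. Thus the limits are pairwise disjoint, contrary to (B).
\end{proof}

Points $t$ as in the lemma will be called \emph{generic}. For a chain $z$, let
$$O(z)=\{t:\lambda^kt\notin\spt\Phi^kz\text{ for some }k\}.$$
This is an increasing union of open sets. A point $t\notin K$ belongs to $O(z)$ exactly when the coefficients of $z$ sum to zero over each class at $t$. We say that $z$ is \emph{null} if $O(z)$ is dense. The null cycles form a submodule $N$ of $Z$. Since $O(\Phi z)=\lambda O(z)$, a chain $z$ is null if and only if $\Phi z$ is null.

\begin{lemma}\label{saturated}
If $0\ne a\in\Lambda$ and $az$ is null, then $z$ is null. Hence $\F N\cap Z=N$.
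\end{lemma}

\begin{proof}
Suppose $z$ is not null. The interior $U$ of the complement of $O(z)$ is then nonempty and bounded; let $s=\inf U$. Write $a=\sum a_gX^g$ and let $g_0$ be the least exponent that occurs. Choose an open interval $J\subset U$ so close to $s$ that $J+g_0-g$ lies to the left of $s$ for all the other exponents $g$. For these $g$, the open set $O(X^gz)$ is dense in $J+g_0$. So at a dense set of points of $J+g_0$, the class sums of $az$ equal those of $a_{g_0}X^{g_0}z$, which are not all zero. Therefore $O(az)$ misses $J+g_0$.
\end{proof}

\begin{lemma}\label{notnull}
If $r>1$, then $H\not\subset\F N$.
\end{lemma}

\begin{proof}
Fix $t\notin K$. We first show that any two vertices of $\tilde\Gamma$ to the left of $t$ are joined by a path staying to the left of $t$. Choose a vertex $o$ and positive generators $g_1,\ldots,g_d$ of $G$. Choose also paths from $o$ to each $o+g_i$ and to one vertex in each $G$-orbit. By following tilings, we may move the two given vertices as far to the left as we like. Translates of the chosen paths then join them to vertices $o+g$ and $o+g'$. Join these two by writing $g'-g$ as a sum of terms $\pm g_i$ and taking the negative steps first. The resulting path never passes more than a fixed distance to the right of $\max(g,g')$, which proves the assertion. The same holds to the right of $t$.

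Now let $\tau_1\in S_1$ and $\tau_2\in S_2$ contain $t$. Join their left ends to the left of $t$, and their right ends to the right of $t$. This gives a cycle $y$ that agrees with $\tau_1-\tau_2$ over a neighborhood of $t$. These two tiles are nowhere eventually coincident, so $y$ is not null. Then $\Phi^ny\in H$ is not null, and by Lemma \ref{saturated} it is not in $\F N$.
\end{proof}

\begin{lemma}\label{existence}
If $d\ge2$, there is an essential null cycle.
\end{lemma}

\begin{proof}
For $t\notin K$ let $S(t)$ be the set of $r$ tiles of $S$ containing $t$. By \eqref{bounded} there are only finitely many such sets up to translation. So every sufficiently long interval contains two points at which the sets $S(t)$ differ by a nonzero translation. This translation lies in $G$ and, again by \eqref{bounded}, can be taken from a fixed finite set. Hence there are $0\ne v\in G$ and points $p_0<p_1<\cdots$ outside $K$, with gaps longer than every tile, such that $S$ and $S+v$ have the same tiles at each $p_l$.

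Let $z_l$ be the sum of the tiles of $S$ that meet $[p_0,p_l]$, minus the corresponding sum for $S+v$. Each of the two sums consists of $r$ paths, and they have the same first tiles and the same last tiles. So $z_l$ is a cycle supported in $[p_0,p_l]$. It is null by Lemma \ref{classes}.

The second sum is the translate by $v$ of a sum that differs from the first by a bounded number of tiles of $S$. Thus the vectors $z_l(1)\in\Z^n$ are bounded. Writing $z_l=\sum m_\tau\tau$ and using \eqref{bounded}, we also get
$$\sum m_\tau|\tau|\,\theta_j(x_\tau)=-r\,\theta_j(v)\,p_l+O(1)\qquad(2\le j\le d).$$
Since $\theta_j(v)\ne0$, the cycle $z_{l'}-z_l$ is essential as soon as $z_{l'}(1)=z_l(1)$ and $p_{l'}-p_l$ is large.
\end{proof}

\begin{lemma}\label{areas}
If $d\geq2$ and $z$ is essential, then the matrix $(a_j(\Phi^lz))$, with $2\le j\le d$ and $0\le l\le d-2$, is invertible. Moreover $\dim W(z)\ge d-1$.
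\end{lemma}

\begin{proof}
The tiles of $\Phi\tau$ contribute $\lambda\lambda_j|\tau|\theta_j(x_\tau)$ to the $j$-th area, plus a constant that depends only on the type of $\tau$. The constants cancel because $z(1)=0$. So $a_j(\Phi^lz)=(\lambda\lambda_j)^la_j(z)$, and the first statement follows from the Vandermonde determinant.

For a chain $y=\sum m_\tau\tau$, define entire functions
$$\psi_j(y)(s)=\sum m_\tau\,\theta_j(|\tau|)\,e^{sx_\tau}.$$
Then $\psi_j(X^gy)=e^{sg}\psi_j(y)$. Suppose that $y$ is a cycle with $y(1)=0$. Evaluating the function $x\,\theta_j(x)$ on the boundary of $y$ gives
$$\sum m_\tau\big(|\tau|\theta_j(x_\tau)+x_\tau\theta_j(|\tau|)+|\tau|\theta_j(|\tau|)\big)=0,$$
and the third terms sum to zero. Hence $\psi_j(y)(s)=-a_j(y)s+O(s^2)$. It follows that $\det(\psi_j(\Phi^lz))$ is not identically zero. As $X^g\mapsto e^{sg}$ embeds $\Lambda$ in the ring of entire functions, the cycles $z,\ldots,\Phi^{d-2}z$ are independent over $\Lambda$.
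\end{proof}

We turn to the converse. A row vector $w=(w_1,\ldots,w_n)\in\Lambda^n$, with $w_i=\sum_h w_{i,h}X^h$, assigns to each $T\in\Omega$ the weighted Dirac comb
$$\mu^w_T=\sum_{i=1}^n\ \sum_{\substack{\tau\in T\\ \text{of type }i}}\ \sum_h w_{i,h}\,\delta_{x_\tau-x_{\rho_i}+h}.$$
There is a constant $D$ with the following property. If $P$ is a connected patch of a tiling $T\subset\TT$, regarded as a chain, and $g$ is farther than $D$ from the two ends of $P$, then the coefficient of $X^g$ in $wP$ is $\mu_T^w(\{g\})$ when $g\in\spt P$ and is $0$ otherwise.

We say that $\mu^w$ has \emph{no Bragg peaks} if, for every $\psi\in C_c(\R)$, the continuous function $T\mapsto\int\psi\,d\mu^w_T$ is orthogonal to all eigenfunctions, including the constants.

\begin{lemma}\label{nonzero}
If $wH\ne0$, then $\mu^w$ is not identically zero.
\end{lemma}

\begin{proof}
Suppose $\mu^w_T=0$ for all $T$. Take $k\ge n$ so large that every $\Phi^k\tau$ is longer than $4D$. For each $\tau\in\TT$ we can write $w\Phi^k\tau=\alpha^+(\tau)-\alpha^-(\tau)$, where the exponents in $\alpha^+(\tau)$ and $\alpha^-(\tau)$ are within $D$ of the right and left ends of $\Phi^k\tau$, respectively. If $\tau$ and $\tau'$ are consecutive in a tiling, then $w\Phi^k(\tau+\tau')$ has no terms near the junction, so $\alpha^+(\tau)=\alpha^-(\tau')$. Thus $\alpha^\pm$ define a function on the vertices of $\tilde\Gamma$, and $\tau\mapsto w\Phi^k\tau$ is its coboundary. Hence $w\Phi^kZ=0$, that is, $wH=0$.
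\end{proof}

\begin{lemma}\label{nobragg}
Suppose $d\ge2$, $z$ is essential, $wW(z)=0$ and $w(1)=0$. Then $\mu^w$ has no Bragg peaks.
\end{lemma}

\begin{proof}
Let $f$ be a continuous eigenfunction, with $|f|=1$ and $f(T-t)=\e(\beta t)f(T)$. Put $\chi_k(g)=\e(\beta\lambda^kg)$ and
$$R_k=\lambda^{-k}\,w(\chi_0)B(\chi_0)B(\chi_1)\cdots B(\chi_{k-1}).$$
For every chain $y$,
\begin{equation}\label{cocycle}
\lambda^{-k}(w\Phi^ky)(\chi_0)=R_k\,y(\chi_k).
\end{equation}
Let $F(T)=\int\psi\,d\mu^w_T$. If $T\supset\Phi^k\rho_1$ and $I=\spt\Phi^k\rho_1$, then
$$\int_IF(T-t)f(T-t)\,dt=f(T)\,\hat\psi(\beta)\,(w\Phi^k\rho_1)(\chi_0)+O(1),$$
where $\hat\psi(\beta)=\int\psi(t)\e(-\beta t)\,dt$. The interval $I$ has length $\lambda^k\omega_1$. By unique ergodicity and \eqref{cocycle}, it is therefore enough to prove that $R_k\to0$. For $\beta=0$ this holds because $w(1)=0$. Assume from now on that $\beta\neq0$.

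The entries of $B(\chi)$ are bounded in modulus by those of $A$, so the sequence $R_k$ is bounded. By (A), $B(\chi_k)\to A$. Thus $R_{k+m}-R_k\lambda^{-m}A^m\to0$ as $k\to\infty$, for each fixed $m$. Since $\lambda^{-m}A^m\to u\omega$, there are scalars $\gamma_k$ with
\begin{equation}\label{perron}
R_k=\gamma_k\omega+o(1).
\end{equation}

Again by (A), there are homomorphisms $\eta_k:G\to\R$ with $\chi_k=\e\circ\eta_k$ and $\eta_k\to0$. For large $k$ and $g$ in a fixed basis of $G$, the numbers $\eta_{k+1}(g)$ and $\eta_k(\lambda g)$ are small and congruent modulo $1$, hence equal. Now $\theta_1,\ldots,\theta_d$ is a basis of $\mathrm{Hom}(G,\C)$, and precomposition with $\lambda$ multiplies $\theta_j$ by $\lambda_j$. Because $\eta_k\to0$, it follows that
$$\eta_k=\sum_{j=2}^dc_{k,j}\theta_j$$
for large $k$. Also $\eta_k\ne0$, since $\beta\lambda^kG$ is dense in $\R$.

Let $y=\Phi^lz$ with $0\le l\le d-2$. As $y(1)=0$, expansion to first order gives
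$$y(\chi_k)=O(\|\eta_k\|),\qquad \omega\,y(\chi_k)=2\pi i\sum_{j=2}^dc_{k,j}\,a_j(y)+O(\|\eta_k\|^2).$$
By Lemma \ref{areas} there is $c>0$ such that, for each large $k$, one of these $d-1$ cycles satisfies $|\omega\,y(\chi_k)|\ge c\|\eta_k\|$. On the other hand, $w\Phi^ky=0$, so \eqref{cocycle} and \eqref{perron} give
$$\gamma_k\,\omega\,y(\chi_k)=o(\|\eta_k\|).$$
Hence $\gamma_k\to0$, and so $R_k\to0$.
\end{proof}

\begin{theorem}\label{main}
Let $\phi$ be a primitive Pisot substitution whose inflation has degree $d\ge2$. The following are equivalent.
\begin{enumerate}
\item[(i)] $(\Omega_\phi,\R)$ does not have pure discrete spectrum.
\item[(ii)] There is an essential cycle $z$ with $H\not\subset W(z)$.
\item[(iii)] There is $w\in\Lambda^n$ such that $\mu^w$ is not identically zero and has no Bragg peaks.
\end{enumerate}
When they hold, $W(z)$ is a $\Phi$-invariant subspace of the twisted homology whose codimension is at least $1$ and at most $b-d$.
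\end{theorem}

\begin{proof}
Assume (i), so that $r>1$. Let $z$ be the essential null cycle of Lemma \ref{existence}. Then $W(z)\subset\F N$, and (ii) follows from Lemma \ref{notnull}.

Assume (ii). There is a linear form on $\F^n$ that vanishes on $W(z)$ but not on $H$. Clear denominators and multiply by $X^g-1$, for some $0\ne g\in G$. This produces $w\in\Lambda^n$ with $wW(z)=0$, $wH\ne0$ and $w(1)=0$. Lemmas \ref{nonzero} and \ref{nobragg} give (iii).

Assume (iii). For a suitable $\psi$, the function $T\mapsto\int\psi\,d\mu_T^w$ is continuous, nonzero and orthogonal to every eigenfunction. The invariant measure has full support, so (i) holds.

The bound on the codimension follows from Lemma \ref{areas} and $\dim\F Z=b-1$.
\end{proof}

\begin{Remark}\rm
If $b=d$, and in particular if $A$ has irreducible characteristic polynomial, there is no room for (ii) and the spectrum is pure discrete. The lemmas also show that the obstruction can be described without reference to null cycles: \emph{any} invariant subspace that contains an essential cycle and does not contain $H$, however it was found, forces continuous spectrum.
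\end{Remark}

\section{Applications}\label{applications}

\subsection{Irreducibility at a root of unity}

Let $\zeta$ be a nontrivial character of $G$ of finite order, with $\zeta(\lambda^kg)=\zeta(g)$ for some $k\geq1$ and all $g\in G$. Let $K(\zeta)$ be the field generated over $K$ by its values, and put
$$B_\zeta=B(\zeta)B(\zeta\circ\lambda)\cdots B(\zeta\circ\lambda^{k-1}).$$
Let $Z_\zeta\subset K(\zeta)^n$ be the kernel of the boundary map evaluated at $\zeta$. That map is onto, since $\tilde\Gamma$ is connected and $\zeta\ne1$. So $Z_\zeta$ has dimension $b-1$, and it is invariant under $B_\zeta$. Let $P_\zeta$ be the characteristic polynomial of $B_\zeta$ on $Z_\zeta$. If $\Gamma$ has one vertex and the $\rho_i$ all begin at $0$, then $P_\zeta(x)=\det(x-B_\zeta)/(x-1)$.

\begin{corollary}\label{test}
Let $d\geq2$. Suppose that, for some $\zeta$ as above, $P_\zeta$ has no factor over $K(\zeta)$ of degree between $1$ and $b-d$. Then $(\Omega_\phi,\R)$ has pure discrete spectrum. In particular this is so if some $P_\zeta$ is irreducible over $K(\zeta)$.
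\end{corollary}

\begin{proof}
Embed $\Lambda$ in $\mathcal O=K(\zeta)[[s]]$ by $X^g\mapsto\zeta(g)e^{sg}$. Then $\Phi^k$ extends to a map $y(s)\mapsto M(s)y(\lambda^ks)$, where $M$ has entries in $\mathcal O$ and $M(0)=B_\zeta$.

For a subspace $V\subset\F^n$, extend scalars to the fraction field of $\mathcal O$, intersect with $\mathcal O^n$, and set $s=0$. Since $\mathcal O$ is a discrete valuation ring, the result is a subspace $V_0\subset K(\zeta)^n$ of the same dimension as $V$. If $\Phi V\subset V$, then $B_\zeta V_0\subset V_0$. We have $(\F Z)_0\subset Z_\zeta$, with equality because the dimensions agree.

If the spectrum is not pure discrete, take $z$ as in Theorem \ref{main}. The characteristic polynomial of $B_\zeta$ on $Z_\zeta/W(z)_0$ is then a factor of $P_\zeta$ of degree between $1$ and $b-d$.
\end{proof}

As an illustration of both directions of Theorem \ref{main}, consider
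\begin{align*}
\phi_1&:\ 1\mapsto132,\quad 2\mapsto241,\quad 3\mapsto1,\quad 4\mapsto2,\\
\phi_2&:\ 1\mapsto123,\quad 2\mapsto142,\quad 3\mapsto1,\quad 4\mapsto2.
\end{align*}
They have the same matrix, with characteristic polynomial $(x^2-2x-1)(x^2-1)$. Here $\lambda=1+\sqrt2$ and $\omega=(\lambda,\lambda,1,1)$. The language of $\phi_1$ contains $11,12,21,13,32,24,41$, and that of $\phi_2$ contains $11,12,21,23,31,14,42$. In both cases, therefore, $G=\Z[\lambda]$ and $\Gamma$ has one vertex, and we may let the $\rho_i$ begin at $0$. As $\det A\ne0$, the space $H=\F Z$ has dimension $3$.

For $\phi_1$, the plane spanned by $\rho_1+\rho_2$ and $\rho_3+\rho_4$ is invariant. It contains the cycle
$$(X^\lambda-1)(\rho_3+\rho_4)-(X^1-1)(\rho_1+\rho_2),$$
whose area is $2(\lambda_2-\lambda)\neq0$. So $\phi_1$ does not have pure discrete spectrum.

For $\phi_2$, take $\zeta(m+m'\lambda)=(-1)^{m+m'}$ and $k=1$. Then
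$$B_\zeta=\begin{pmatrix}1&1&1&0\\-1&1&0&1\\1&0&0&0\\0&-1&0&0\end{pmatrix},\qquad P_\zeta(x)=x^3-x^2+x+1.$$
This cubic is irreducible over $\Q$, hence over $\Q(\sqrt2)$. So $\phi_2$ has pure discrete spectrum. No power of $\phi_2$ is injective on initial letters or on final letters, so the theorem of \cite{B2} does not apply to it.

\subsection{Integer and quadratic inflations}

The example shows that the substitution matrix does not determine the coincidence rank. In low degree it does restrict it. Write $\det(x-A)=p(x)q(x)$, with $p$ the minimal polynomial of $\lambda$, and let $\mathcal F=\sum\Z u_i$ be the group generated by the tile frequencies. It is a $\Z[\lambda]$-module, since $Au=\lambda u$.

\begin{theorem}\label{congruence}
Suppose that $\lambda$ is an integer or a quadratic unit. Then $q(\lambda)/r$ is an algebraic integer.
\end{theorem}

\begin{proof}
The adjugate of $\lambda-A$ is $p'(\lambda)q(\lambda)\,u\omega$, and its entries are in $\Z[\lambda]$. Since $G\subset\sum\Z\omega_i$, this gives
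\begin{equation}\label{adj}
p'(\lambda)q(\lambda)\,\mathcal F\,G\subset\Z[\lambda].
\end{equation}
For $\tau\in\TT$ let $R(\tau)=\{h\in G:\tau\in S+h\}$. As a subset of the line, $R(\tau)$ has density $ru_i$, where $i$ is the type of $\tau$. Also $R(\tau+g)=R(\tau)+g$. By Lemma \ref{classes}, if $\mathcal C$ is a class at a generic point, then
\begin{equation}\label{partition}
G\text{ is the disjoint union of the sets }R(\tau),\ \tau\in\mathcal C.
\end{equation}

If $d=1$, then $G=h\Z$ for some $h>0$, and $\mathcal C$ is finite. Taking densities in \eqref{partition} gives $1/h\in r\mathcal F$. Now \eqref{adj} shows that $q(\lambda)/r\in\Z$.

Let $\lambda$ be a quadratic unit. Write $\bar x$ for $\theta_2(x)$, and let $\Delta$ be the covolume of the lattice $\{(g,\bar g):g\in G\}$. We will prove that
\begin{equation}\label{freq}
\bar G/\Delta\subset r\mathcal F.
\end{equation}
By \eqref{bounded} there is $D$ with $|\bar h-\bar x_\tau|<D$ for all $\tau\in\TT$ and $h\in R(\tau)$. Fix a class at a generic point, and let $P$ be the finite set of its tiles $\tau$ for which $R(\tau)$ meets the band $\{h\in G:|\bar h|\le D\}$. The sets $R(\tau)$, $\tau\in P$, cover the band. There are also an integer $k$ and a tile $\tau_0$ that belongs to $\Phi^k\tau$ for every $\tau\in P$.

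Let $v\ne0$ be a return vector. By primitivity, some $\Phi^j\tau_0$ contains two tiles $\tau_1$ and $\tau_1+v$. Put $g=\lambda^{-k-j}v$, which is in $G$ because $\lambda$ is a unit. The tile $\tau_1+v$ belongs to $\Phi^{k+j}\tau$ for every $\tau\in P\cup(P+g)$. So $P\cup(P+g)$ is contained in a single class $\mathcal C$ at some generic point. Define
$$U=\bigcup_{\tau\in\mathcal C,\ \bar x_\tau<0}R(\tau),\qquad V=\bigcup_{\tau\in\mathcal C,\ \bar x_\tau<\bar g}R(\tau).$$

We claim that $V=U+g$. If $\bar h<-D$, then $h\in U$ and $h+g\in V$. If $\bar h>D$, then $h\notin U$ and $h+g\notin V$. If $|\bar h|\le D$, then $h\in R(\tau)$ for some $\tau\in P$, and $h+g\in R(\tau+g)$. Both $\tau$ and $\tau+g$ are in $\mathcal C$, so by \eqref{partition} each of the statements $h\in U$ and $h+g\in V$ is equivalent to $\bar x_\tau<0$. This proves the claim.

Suppose $\bar g>0$; in the other case exchange $U$ and $V$. Then $U\subset V$, and $V\setminus U$ is a finite disjoint union of sets $R(\tau)$. Its density therefore lies in $r\mathcal F$. By the claim, $V\setminus U$ is also a set of representatives for $G/\Z g$ on which $\bar h$ is bounded. Moving each of its points by a bounded multiple of $g$ turns it into $\{h\in G:0\le\bar h<\bar g\}$, which has density $\bar g/\Delta$. Thus $\bar g/\Delta\in r\mathcal F$. Since $\bar\lambda\in\Z[\lambda]$, it follows that $\bar v/\Delta\in r\mathcal F$. Return vectors generate $G$, so \eqref{freq} holds.

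Let $\mathfrak o$ be the multiplier ring of $G$, with discriminant $\delta$, and write $\Z[\lambda]=\Z+c\,\mathfrak o$. Then $p'(\lambda)=c\sqrt\delta$. In a quadratic field one has $G\bar G=(\Delta/\sqrt\delta)\,\mathfrak o$ (\cite[Chapter 2, \S7]{BoS}). Combining \eqref{adj} and \eqref{freq}, we obtain
$$\frac{c\,q(\lambda)}{r}\,\mathfrak o\subset\Z+c\,\mathfrak o.$$
The largest $\mathfrak o$-submodule of $\Z+c\,\mathfrak o$ is $c\,\mathfrak o$. Hence $q(\lambda)/r\in\mathfrak o$.
\end{proof}

For $\phi_1$ above, $q(\lambda)=2\lambda$, so its coincidence rank is exactly $2$. If $\lambda$ is the golden mean and $q(x)=x^a(x-1)^{a'}(x+1)^{a''}$, then $q(\lambda)$ is a unit. Every primitive substitution with such a characteristic polynomial therefore has pure discrete spectrum, whatever the size of its alphabet and the order of the letters in its words.

\begin{corollary}
If $\lambda$ is a quadratic unit and $(\Omega_\phi,\R)$ does not have pure discrete spectrum, then $\dim \check H^1(\Omega_\phi;\Q)\ge4$.
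\end{corollary}

\begin{proof}
By (A), the group $E$ of eigenvalues is the dual of $G$ for the trace form, namely $\bar G/\Delta$. Regard $\check H^1=\check H^1(\Omega_\phi;\Z)$ as the group of homotopy classes of maps to the circle, and let $\nu:\check H^1\to\R$ be the mean winding number along the flow. The eigenfunctions give a subgroup $E'$ that $\nu$ maps isomorphically onto $E$. The quotient $\check H^1/E'$ is torsion-free, because a continuous root of an eigenfunction is again an eigenfunction (compare \cite{BKS}).

A map that winds once across each tile of type $i$, and is constant elsewhere, has winding number $u_i$. By \eqref{freq}, the group $\nu(\check H^1)/E$ thus contains $(r^{-1}E)/E\cong(\Z/r\Z)^2$. If $\check H^1$ had rank at most $3$, then $\check H^1/E'$ would be a subgroup of $\Q$. Every finite subgroup of its quotient $\nu(\check H^1)/E$ would then be cyclic, which forces $r=1$.
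\end{proof}

\end{document}
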